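\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{con}{Conjecture}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\mathrm{Re}\,}
\newenvironment{pf}{\noindent\emph{Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{The Birkhoff problem for magnetic billiards in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the billiard of a charged particle of fixed speed within a smooth closed hypersurface of positive curvature in $\R^n$, $n\ge3$, in a nonzero constant magnetic field $\kappa$. We determine all integrable cases for three notions of integrability: convex caustics accumulating on the boundary, commuting first integrals polynomial in momenta, and commuting analytic first integrals. The three notions turn out to be equivalent. They hold exactly when $n$ is even, $\kappa$ is proportional to an orthogonal complex structure, and the table is a Hermitian ellipsoid. In particular, there are no integrable tables in $\R^3$, while in every even dimension $n\ge4$ there are integrable tables other than balls.\footnote{{\sc msc:} 37C83, 37J30, 37J35, 53A15. {\sc keywords:} magnetic billiards; Birkhoff conjecture; caustics; Liouville integrability; Joachimsthal integral.}
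\end{abstract}

\section{Introduction}

Let $D\subset\R^n$, $n\ge3$, be a bounded convex domain whose boundary $S$ is $C^\infty$-smooth and has positive definite second fundamental form. We study a particle which moves within $D$ according to
\begin{equation}\label{motion}
\dot\gamma=p,\qquad \dot p=\kappa p,\qquad |p|=1,
\end{equation}
and is reflected elastically from $S$. The constant matrix $\kappa\in\mathrm{so}(n)$, $\kappa\ne0$, is the magnetic field. No restriction is imposed on its strength.

Planar magnetic billiards were introduced by Robnik and Berry \cite{RB}, see also \cite{BK}. The magnetic version of the Birkhoff problem asks which tables are integrable. In the plane the expected answer is the disc, which is recorded in \cite{Open} as the only known example. Bialy proved that a totally integrable table in a weak field is a disc \cite{Bi}. Obstructions to polynomial first integrals were found by Bialy and Mironov \cite{BM} and, for strong fields, by Bialy, Mironov and Shalom \cite{BMS}, see also \cite{Bh}. All these results concern $n=2$. For $n\ge3$ and $\kappa=0$, Berger \cite{Be} and Gruber \cite{Gr} proved that only ellipsoids have convex caustics. Their arguments use the geometry of straight lines, and we know of no earlier classification for $n\ge3$, $\kappa\ne0$.

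In this paper we solve the magnetic Birkhoff problem for all $n\ge3$, in its geometric, polynomial and analytic forms (Theorem \ref{main}). The answer differs from the one suggested by the plane. If $\kappa^2$ is a scalar matrix, the integrable tables are the ellipsoids whose matrix commutes with $\kappa$. Otherwise, and so for every odd $n$, no table is integrable, not even the ball.

The integrable cases are constructed in Theorem \ref{examples}. Larmor's theorem relates them to the classical ellipsoidal billiard with the Hooke potential \cite{KT,Fe,Jo}. Most of the paper is devoted to the converse. Its main object is the Lagrange multiplier $\mu$ of the motion constrained to $S$. We show that each kind of integrability forces $\mu$ to divide its own time derivative (Propositions \ref{pcaustic}, \ref{ppoly}, \ref{panal}), and we find all pairs $(S,\kappa)$ with that property (Theorem \ref{rigid}).

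\section{Magnetic billiards}

Throughout the paper $m=n-1\ge2$.

\subsection{The gliding flow}

Let $\nu$ be the inner unit normal of $S$, $A=-d\nu$ the shape operator, $h(v,w)=\langle Av,w\rangle$ the second fundamental form, and $\nabla$ the Levi-Civita connection. Along $S$ we decompose the field into tangential and normal parts:
\[
\kappa v=Yv+\beta(v)\nu,\qquad \kappa\nu=-B,\qquad \beta(v)=\langle B,v\rangle,\qquad v\in T_xS .
\]
The operator $Y$ is skew-symmetric. Since $\kappa$ is constant,
\begin{equation}\label{structure}
\nabla_vB=YAv,\qquad (\nabla_vY)w=\beta(w)Av-h(v,w)B .
\end{equation}

The motion constrained to $S$ is given by $\dot x=v$, $\nabla_tv=Yv$ or, equivalently, by
\[
\dot x=v,\qquad \dot v=\kappa v+\mu\nu,\qquad \mu(x,v)=h(v,v)-\beta(v).
\]
We call its restriction to the unit tangent bundle $\Sigma$ of $S$ the \emph{gliding flow}, and denote it by $\Phi^t$. Its vector field is $X$, and $\dot g=Xg$ for functions $g$ on $\Sigma$. From \eqref{structure},
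\begin{equation}\label{mudot}
\dot\mu=\nabla h(v,v,v)+3h(Yv,v)-\beta(Yv).
\end{equation}
Since $\mu(x,v)+\mu(x,-v)>0$, the open set $\Sigma_+=\{\mu>0\}$ meets every fibre $\Sigma_x$.

We say that the \emph{Joachimsthal condition} holds at $x\in S$ if
\begin{equation}\label{J}
\dot\mu=\big(\alpha(v)+\alpha_0\big)\mu\qquad\text{for all } v\in\Sigma_x,
\end{equation}
with some $\alpha\in T_x^*S$, $\alpha_0\in\R$. Let $v_1,\dots,v_m$ be the components of $v$ in a local orthonormal frame. The functions $\mu,v_1\mu,\dots,v_m\mu$ are linearly independent on every $\Sigma_x$, and \eqref{J} says that $\dot\mu$ belongs to their span. Thus \eqref{J} amounts to the vanishing of certain minors, which are smooth in $x$, and analytic if $S$ is analytic. In particular, it holds on a closed subset of $S$. If it holds everywhere, then $\alpha$ and $\alpha_0$ are smooth.

\subsection{Three notions of integrability}

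An \emph{arc} is a maximal piece of a solution of \eqref{motion} lying in $D$. It \emph{touches} a convex body $K$ if it meets $K$ but not the interior of $K$. A compact convex body $K\subset D$ is a \emph{caustic} if, of any two arcs joined by a reflection, one touches $K$ if and only if the other does. Caustics $K_j$ \emph{accumulate on $S$} if every compact subset of $D$ lies in $K_j$ for large $j$. They need not be smooth or nested.

The equations \eqref{motion} are Hamiltonian, with $H=|p|^2/2$ and the bracket
\[
\{\gamma_i,\gamma_j\}=0,\qquad \{\gamma_i,p_j\}=\delta_{ij},\qquad \{p_i,p_j\}=\kappa_{ij}.
\]
A \emph{first integral} is a smooth function on an open subset of $\overline D\times S^{n-1}$ which is constant along solutions of \eqref{motion} and unchanged by reflections. We extend it to be homogeneous of degree zero in $p$. First integrals \emph{commute} if their bracket vanishes for $|p|=1$. Only this energy level is used, so a complete set consists of $m$ functions.

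The billiard is \emph{polynomially integrable} if it has $m$ commuting first integrals, defined for $\gamma$ in a neighborhood of $S$ in $\overline D$, which are polynomial in $p\in S^{n-1}$ with smooth coefficients and have independent differentials on a dense set.

It is \emph{analytically integrable near $z\in\Sigma_+$} if $S$ is real-analytic and there are $m$ functionally independent commuting first integrals which are analytic in a neighborhood of $z$ in $\R^n\times S^{n-1}$. This local property is implied by Liouville integrability with analytic first integrals on the whole phase space.

\subsection{The billiard map near the boundary}

Near $S$ write $\gamma=x+r\nu(x)$, $p=w+u\nu(x)$, where $x\in S$, $w\in T_xS$. The equations \eqref{motion} become
\begin{equation}\label{fermi}
\begin{aligned}
&\dot x=(\Id-rA)^{-1}w, &\qquad& \nabla_tw=Yw+u(A\dot x-B),\\
&\dot r=u, && \dot u=\beta(w)-h(\dot x,w).
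\end{aligned}
\end{equation}
For $z=(x,v)\in\Sigma_+$ and small $\theta>0$, consider the arc which leaves $x$ with the velocity $\sqrt{1-\theta^2}\,v+\theta\nu$. Let $t_1$ be its length and $T(z,\theta)=(z_1,\theta_1)$ the data after the next reflection. The map $T$ preserves the restriction $\Omega$ of the symplectic form, which is nondegenerate for $\theta\ne0$. We need the following form of Lazutkin's expansion \cite{La}.

\begin{lem}\label{lazutkin}
The map $T$ extends smoothly, and analytically if $S$ is analytic, to a neighborhood of $\Sigma_+\times\{0\}$, and
\begin{equation}\label{T}
t_1=\frac{2\theta}{\mu}+O(\theta^2),\quad z_1=\Phi^{t_1}(z)+O(\theta^2),\quad \theta_1=\theta+\frac{2\dot\mu}{3\mu^2}\theta^2+O(\theta^3).
\end{equation}
Suppose that $\Phi^t(z)\in\Sigma_+$ for $t$ in a compact interval containing $0$. Then the reflections $(z_i,\theta_i)=T^i(z,\theta)$ occurring at times $t_i$ in this interval satisfy, locally uniformly in $z$,
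\begin{equation}\label{adiabatic}
z_i=\Phi^{t_i}(z)+O(\theta),\qquad \theta_i=\theta\,\big(\mu(z_i)/\mu(z)\big)^{1/3}+O(\theta^2).
\end{equation}
\end{lem}

\begin{pf}
The regularity follows from the implicit function theorem applied to $r(t)/t$. For $t=O(\theta)$ we have $u=O(\theta)$ and $r=O(\theta^2)$. Hence \eqref{fermi} gives
\[
(x(t),w(t))=\Phi^t(z)+O(\theta^2),\qquad \ddot r=-\mu(z)-\dot\mu(z)t+O(\theta^2).
\]
Therefore $t_1=2\theta/\mu-4\dot\mu\theta^2/(3\mu^3)+O(\theta^3)$, and $\theta_1=-\dot r(t_1)$ has the stated form. By \eqref{T}, the quantity $\theta\mu^{-1/3}$ changes by $O(\theta^3)$ under $T^{\pm1}$. There are $O(1/\theta)$ reflections in the given interval, so summation and Gronwall's inequality give \eqref{adiabatic}.
\end{pf}

\section{Billiards within Hermitian ellipsoids}

Assume that $\kappa^2=-4c^2\Id$, $c>0$, and that $D=\{\langle M\gamma,\gamma\rangle<1\}$ with $M\kappa=\kappa M$. Then $n=2l$, and we can identify $\R^n$ with $\C^l$ so that $\kappa$ is multiplication by $2c\sqrt{-1}$ and
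\begin{equation}\label{hermitian}
D=\Big\{\frac{|\gamma_1|^2}{a_1}+\dots+\frac{|\gamma_l|^2}{a_l}<1\Big\},\qquad 0<a_1\le\dots\le a_l .
\end{equation}
We call $D$ a \emph{Hermitian ellipsoid}. Magnetic geodesics on such ellipsoids are considered in \cite{DMS}.

The variables $\gamma$ and $\xi=p-\kappa\gamma/2$ are canonical, and
\begin{equation}\label{larmor}
2H=|\xi|^2+c^2|\gamma|^2+2c\sum_jJ_j,\qquad J_j=\mathrm{Im}(\bar\gamma_j\xi_j).
\end{equation}
Thus the flow is that of an isotropic oscillator, composed with a rotation which preserves $D$. We can therefore use the first integrals of the Hooke billiard (see \cite{Fe,Jo}). Put
\[
P_\lambda=\sum_j\frac{|\gamma_j|^2}{a_j-\lambda}-1,\qquad
R_\lambda=\sum_j\frac{\re(\bar\gamma_j\xi_j)}{a_j-\lambda},\qquad
Q_\lambda=\sum_j\frac{|\xi_j|^2}{a_j-\lambda}-c^2 .
\]

\begin{lem}\label{delta}
The functions $\Delta_\lambda=R_\lambda^2-P_\lambda Q_\lambda$ commute with each other and are unchanged by reflections.
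\end{lem}

\begin{pf}
Functions denoted by the same letter commute, and
\begin{gather*}
\{P_\lambda,R_{\lambda'}\}=2\frac{P_\lambda-P_{\lambda'}}{\lambda-\lambda'},\qquad
\{R_\lambda,Q_{\lambda'}\}=2\frac{Q_\lambda-Q_{\lambda'}}{\lambda-\lambda'},\\
\{P_\lambda,Q_{\lambda'}\}=4\frac{R_\lambda-R_{\lambda'}}{\lambda-\lambda'} .
\end{gather*}
The Leibniz rule gives $\{\Delta_\lambda,\Delta_{\lambda'}\}=0$. Since $\kappa\gamma$ is tangent to $S$, a reflection has the form $\xi\mapsto\xi+sM\gamma$, $s\in\R$, and preserves $|\xi|$. By partial fractions and $P_0=0$, it acts as
\[
R_\lambda\mapsto R_\lambda+\frac s\lambda P_\lambda,\qquad
Q_\lambda\mapsto Q_\lambda+\frac{2s}\lambda R_\lambda+\frac{s^2}{\lambda^2}P_\lambda ,
\]
and so preserves $\Delta_\lambda$.
\end{pf}

\begin{thm}\label{examples}
The magnetic billiard within a Hermitian ellipsoid has $n-1$ commuting first integrals which are polynomial in $(\gamma,p)$, have degree at most two in $p$, and are independent on a dense subset of the level $|p|=1$. The confocal ellipsoids $\{P_\lambda\le0\}$, $0<\lambda<a_1$, are caustics.
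\end{thm}

\begin{pf}
Divide the indices into blocks $I$ with equal $a_j$. Let
\[
C_{ij}=|\gamma_i|^2|\xi_j|^2+|\gamma_j|^2|\xi_i|^2-2\re(\bar\gamma_i\xi_i)\re(\bar\gamma_j\xi_j)
\]
be the sum of the squares of the four angular momenta which mix the $i$-th and the $j$-th plane. Consider the $2l$ functions $J_1,\dots,J_l$,
\[
E_I=\sum_{j\in I}\Big(|\xi_j|^2+c^2|\gamma_j|^2+\sum_{i\notin I}\frac{C_{ij}}{a_j-a_i}\Big),\qquad
L_j=\sum_{i\in I,\ i<j}C_{ij},
\]
where, in $L_j$, $j\in I$ is not the first index of its block. The function $E_I$ is the coefficient of $(a_j-\lambda)^{-1}$, $j\in I$, in $\Delta_\lambda$. The functions $J_j$, $L_j$ are polynomials in the momenta of the groups $SO(2|I|)$, which preserve $D$ and $\Delta_\lambda$. Hence they are unchanged by reflections and commute with all $E_I$. They also commute with each other: the $J_j$ commute with all $C_{ik}$, and the partial sums of $L_j+J_j^2$ over a block (with $L_j=0$ for its first index) are the quadratic Casimir functions of the chain $\mathrm{so}(2)\subset\mathrm{so}(4)\subset\cdots$. By \eqref{larmor}, $2H=\sum E_I+2c\sum J_j$. So we have $2l$ commuting first integrals.

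To prove independence, take $\gamma=(\varepsilon,\dots,\varepsilon)$ and $\xi_j=x_j+\sqrt{-1}\,y_j$. As $\varepsilon\to0$, the functions $J_j/\varepsilon$, $L_j/\varepsilon^2$, $E_I$ tend to
\[
y_j,\qquad \sum_{i\in I,\ i<j}\big((x_i-x_j)^2+y_i^2+y_j^2\big),\qquad \sum_{j\in I}(x_j^2+y_j^2).
\]
These homogeneous polynomials are independent. Indeed, each one of the second kind involves a new variable $x_j$ and is invariant under a common shift of the $x_i$, $i\in I$, while the last one is not invariant. Their Jacobian is thus nonzero at some unit vector $\xi$. It follows that the $2l$ differentials are independent at some point of the level $|p|=1$ and, by analyticity, on a dense subset of it. It remains to omit one of the $E_I$.

Solutions of \eqref{motion} are now circles, and along each of them $P_\lambda=k_0+k_1\cos(2ct+k_2)$ with constant $k_i$. From $\dot P_\lambda=2R_\lambda$ and $\dot R_\lambda=Q_\lambda-c^2P_\lambda$ we get
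\[
\Delta_\lambda=c^2(k_1^2-k_0^2)=-c^2\,\max P_\lambda\cdot\min P_\lambda .
\]
Let $0<\lambda<a_1$. On a circle crossing $S$ we have $\max P_\lambda>0$, and the formula for $P_0$ shows that the circle has only one arc in $D$. This arc touches $\{P_\lambda\le0\}$ if and only if $\Delta_\lambda=0$. Lemma \ref{delta} completes the proof.
\end{pf}

\section{Hypersurfaces satisfying the Joachimsthal condition}

In this section we assume that \eqref{J} holds at all points of $S$. By \eqref{mudot}, its even and odd parts in $v$ are equivalent to the homogeneous identities
\begin{align}
&3h(Yv,v)+\alpha(v)\beta(v)=\alpha_0h(v,v),\label{even}\\
&\nabla h(v,v,v)=\alpha(v)h(v,v)+b(v)|v|^2,\qquad b=\beta\circ(Y-\alpha_0).\label{odd}
\end{align}
The tensor $\nabla h$ is symmetric by the Codazzi equations, so it is determined by \eqref{odd}.

\begin{lem}\label{three}
The case $n=3$ is impossible.
\end{lem}

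\begin{pf}
Here $\kappa$ is the vector product with a nonzero vector $\vec\kappa$, and $B=\nu\times\vec\kappa$ vanishes only at the two points of $S$ where $\nu$ is parallel to $\vec\kappa$. Elsewhere take an oriented orthonormal frame $e_1,e_2$ with $B=\rho e_1$, $\rho>0$. Then $Ye_1=\sigma e_2$, $Ye_2=-\sigma e_1$, where $|\sigma|=|\langle\vec\kappa,\nu\rangle|$. Put $\tau=\sigma/\rho$. The three coefficients of \eqref{even} give
\begin{gather*}
\alpha_0=-\frac{3\sigma h_{12}}{h_{22}},\qquad
\alpha(e_1)=-3\tau h_{12}\Big(1+\frac{h_{11}}{h_{22}}\Big),\\
\alpha(e_2)=-3\tau\Big(h_{22}-h_{11}+\frac{2h_{12}^2}{h_{22}}\Big).
\end{gather*}
By \eqref{structure} and \eqref{odd},
\[
\nabla_{e_1}e_1=\tau h_{11}e_2,\qquad
3\nabla h(e_1,e_1,e_2)=\alpha(e_2)h_{11}+2\alpha(e_1)h_{12}-\rho\sigma .
\]
Consequently,
\begin{align*}
e_1(h_{12})&=\nabla h(e_1,e_1,e_2)+\tau h_{11}(h_{22}-h_{11})\\
&=-\tau\Big(h_{12}^2\Big(2+\frac{4h_{11}}{h_{22}}\Big)+\frac{\rho^2}3\Big).
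\end{align*}
Cut $S$ by a plane orthogonal to $\vec\kappa$ passing close to a zero of $B$. The section is a closed integral curve of $e_1$ on which $\tau\ne0$. The function $h_{12}$ is strictly monotone along it, a contradiction.
\end{pf}

\begin{lem}\label{scalar}
Let $n\ge4$. At every point where $B\ne0$ we have $\alpha_0=0$ and $YB=0$.
\end{lem}

\begin{pf}
Differentiate \eqref{even} covariantly in the direction $v$, and substitute \eqref{structure}, \eqref{even} and the polarization of \eqref{odd}. We obtain
\begin{equation}\label{cubic}
\ell(v)h(v,v)+\beta\big((Y-\alpha_0)^2v\big)|v|^2+\beta(v)q(v)=0,
\end{equation}
where
\begin{align*}
\ell(v)&=\alpha(Yv)-3h(B,v)-d\alpha_0(v)-\tfrac23\alpha_0\alpha(v),\\
q(v)&=(\nabla_v\alpha)(v)+3|Av|^2-\tfrac13\alpha(v)^2 .
\end{align*}
Fix a point with $B\ne0$ and let $W=\ker\beta$. Since $\dim W\ge2$, the polynomial $|v|^2$ on $W$ is irreducible over $\R$. There are two cases.

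(a) \emph{The form $h|_W$ is not proportional to the metric.} Then \eqref{cubic} shows that $\ell$ and $\beta\circ(Y-\alpha_0)^2$ vanish on $W$. Evaluating the latter at $YB\in W$ we get $\alpha_0|YB|^2=0$. If $YB=0$, then $Y$ preserves $W$, and the trace of \eqref{even} over $W$ gives $\alpha_0=0$. So $\alpha_0=0$ in any event.

(b) \emph{The form $h|_W$ is proportional to the metric.} Then \eqref{even} on $W$ reads
\[
3\beta(Yv)h(B,v)=\alpha_0|B|^2h(v,v).
\]
A product of two linear forms on $W$ is not definite, so $\alpha_0=0$. One of the factors then vanishes on $W$, that is, $YB=0$ or $AB$ is parallel to $B$.

Thus $\alpha_0=0$ on the open set $\{B\ne0\}$. There, the trace of \eqref{even} gives $\alpha(B)=0$. Differentiating this along $B$ we find $(\nabla_B\alpha)(B)=-\alpha(YAB)$, whence $q(B)=-\ell(AB)$. Now \eqref{cubic} with $v=B$ becomes
\[
|B|^2|YB|^2=\ell\big(h(B,B)B-|B|^2AB\big).
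\]
The argument of $\ell$ lies in $W$, and it is zero if $AB$ is parallel to $B$. In both cases $YB=0$.
\end{pf}

We use the Maschke--Pick--Berwald theorem in the following form (see \cite{NP}): \emph{a connected smooth hypersurface in $\R^n$, $n\ge3$, with nondegenerate $h$ lies in a quadric if at each point the cubic form $\nabla h(v,v,v)$ is divisible by $h(v,v)$.}

\begin{thm}\label{rigid}
If the Joachimsthal condition holds on $S$, then $n$ is even, $\kappa^2$ is scalar, and $D$ is a translate of a Hermitian ellipsoid.
\end{thm}

\begin{pf}
By Lemmas \ref{three} and \ref{scalar}, $\kappa^2\nu=-YB-|B|^2\nu=-|B|^2\nu$ on $S$. Every unit vector is a normal of $S$, so $\kappa^2$ is scalar. As $\kappa\ne0$, $n$ is even and $B$ has no zeros. Hence $\alpha_0=0$ and $b=0$, and by \eqref{odd} $S$ is an ellipsoid. After a translation it is given by $\langle Mx,x\rangle=1$. Then
\[
\nu=-\frac{Mx}{|Mx|},\qquad h(v,w)=\frac{\langle Mv,w\rangle}{|Mx|},\qquad \alpha(v)=-3\frac{\langle Mv,Mx\rangle}{|Mx|^2},
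\]
where the last formula is obtained by differentiating $h(v,v)$ along a geodesic. With $Yv=\kappa v-\beta(v)\nu$, the identity \eqref{even} reduces to $\langle Mv,\kappa v\rangle=0$. Every vector is tangent to $S$ somewhere, so $M\kappa=\kappa M$.
\end{pf}

\section{Caustics near the boundary}

Suppose that caustics $K_j$ accumulate on $S$. For large $j$ the depth
\[
\delta_j(x)=\min\{r>0\,\vert\, x+r\nu(x)\in K_j\},\qquad x\in S,
\]
is well defined, and it tends to zero uniformly.

\begin{lem}\label{blowup}
Let $x_j\in S$ and $\varepsilon_j=\delta_j(x_j)$.

{\rm(i)} If $x_j'\in S$ and $|x_j'-x_j|=O(\sqrt{\varepsilon_j})$, then $\delta_j(x_j')/\varepsilon_j\to1$.

{\rm(ii)} If $(x_j,v_j)\to z\in\Sigma_+$, $\theta_j\to0$, and the arc with the initial data $(x_j,v_j,\theta_j)$ touches $K_j$, then $\theta_j^2/\varepsilon_j\to2\mu(z)$.
\end{lem}

\begin{pf}
For $z$ in a compact subset of $\Sigma_+$, let $\Theta_j(z)$ be the least $\theta$ for which the arc with the data $(z,\theta)$ meets $K_j$. It tends to zero as $j\to\infty$. Fix $N$ and consider the arcs with the data $T^i(z,\theta)$, $|i|\le N$, as $\theta$ grows from zero. At the first moment when one of them meets $K_j$, that arc touches $K_j$, and then all of them do. Therefore, for large $j$,
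\begin{equation}\label{first}
\text{these arcs all miss $K_j$ if $\theta<\Theta_j(z)$, and all touch it if $\theta=\Theta_j(z)$.}
\end{equation}

\emph{Rescaling.} It suffices to prove the assertions along a subsequence, so let $x_j\to x$. Take Cartesian coordinates centered at $x_j$, with the last axis along $\nu(x_j)$. Divide the tangential coordinates by $\sqrt{\varepsilon_j}$ and the normal one by $\varepsilon_j$, and denote the result by $(y,y_n)$. Then $S$ converges to the paraboloid $y_n=h(y,y)/2$, and its normals to vertical lines. Along a subsequence, $K_j$ converges on compact sets to a closed convex set $K_\infty$, which contains the vertical ray starting at $(0,1)$. Hence
\[
K_\infty=\{y_n\ge h(y,y)/2+\psi(y)\},\qquad 0\le\psi\le+\infty .
\]
Fix $v$ with $\mu=\mu(x,v)>0$. By Lemma \ref{lazutkin} and its proof, trajectories whose initial points tend to $y$, whose directions tend to $v$, and for which $\theta/\sqrt{\varepsilon_j}\to\vartheta$, converge to a chain of arcs over the line $y+tv$. The height of the chain above the paraboloid is the periodic extension of
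\[
\vartheta t-\mu t^2/2,\qquad 0\le t\le2\vartheta/\mu .
\]

\emph{The function $\psi$ is finite.} The arc passing through $x_j+\varepsilon_j\nu(x_j)\in K_j$ parallel to $T_{x_j}S$, in a direction tending to $v$, has initial data $(z_j',\theta_j')$ with $\theta_j'=O(\sqrt{\varepsilon_j})$. Thus $\Theta_j(z_j')=O(\sqrt{\varepsilon_j})$. All arcs of the trajectory with the data $(z_j',\Theta_j(z_j'))$ touch $K_j$. By \eqref{adiabatic}, for every real $t$ the set $\{\psi<\infty\}$ contains a point whose distance from $tv$ is bounded independently of $t$. This set is convex and the admissible $v$ span $\R^m$, so it is all of $\R^m$.

It follows that $\psi$ is continuous and $\psi(0)=1$. Also, $\delta_j(x_j')/\varepsilon_j\to\psi(y)$ whenever the rescaled points $x_j'$ tend to the point of the paraboloid over $y$. Here and below we use that, by convexity, compact subsets of the interior of $K_\infty$ lie in the interior of the rescaled $K_j$ for large $j$.

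\emph{The function $\psi$ is constant.} Let $\psi(y)>0$. For initial data tending to $(y,v)$, the numbers $\Theta_j/\sqrt{\varepsilon_j}$ converge to
\[
\Theta(y)=\inf_{t>0}\big(\psi(y+tv)/t+\mu t/2\big)\in(0,\infty).
\]
Put $k=\Theta(y)^2/(2\mu)$. By \eqref{first}, the chains with $\vartheta<\Theta(y)$ miss the interior of $K_\infty$. Looking at their highest points we get
\[
\psi\big(y+(2i+1)\vartheta v/\mu\big)\ge\vartheta^2/(2\mu),\qquad i\in\mathbb Z,\quad 0<\vartheta<\Theta(y).
\]
Hence $\psi>0$ on the whole line, and $\liminf_{t\to\infty}\psi(y+tv)\ge k$. On the other hand, each arc of the chain with $\vartheta=\Theta(y)$ meets $K_\infty$, so this lower limit equals $k$. Thus $k$ is the same for all starting points on the line. Every limit arc of height $k$ over the line therefore touches $K_\infty$. This gives $\psi\ge k$ on the line, so each such arc touches at its highest point, and $\psi=k$ on the line. Since the directions $v$ span $\R^m$, we conclude that $\psi\equiv1$.

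This proves (i). In (ii), let $\vartheta\in[0,\infty]$ be a limit point of $\theta_j/\sqrt{\varepsilon_j}$. If $\vartheta^2<2\mu$, the limit arc misses $K_\infty$. If $\vartheta^2>2\mu$, the limit arc, which is a vertical ray for $\vartheta=\infty$, meets the interior of $K_\infty$. Both possibilities contradict the touching.
\end{pf}

\begin{prop}\label{pcaustic}
If caustics accumulate on $S$, then \eqref{J} holds on $S$.
\end{prop}

\begin{pf}
Let $z(t)=(x(t),v(t))$, $0\le t\le t_*$, be a gliding trajectory in $\Sigma_+$. All arcs of the billiard trajectory with the data $(z(0),\Theta_j(z(0)))$ touch $K_j$. Apply Lemma \ref{blowup} at its initial point and at its last reflection before the time $t_*$. Together with \eqref{adiabatic}, this gives
\begin{equation}\label{ratio}
\lim_{j\to\infty}\Big(\frac{\delta_j(x(t_*))}{\delta_j(x(0))}\Big)^3=\frac{\mu(z(0))}{\mu(z(t_*))}.
\end{equation}
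Fix $(x_0,v_0)\in\Sigma_+$. The map sending $(t,v)$ to the base point of $\Phi^t(x_0,v)$ is a local diffeomorphism for small $t>0$ and $v$ near $v_0$. By \eqref{ratio}, arbitrarily close to $x_0$ there is an open set $O\subset S$ on which $\chi=\lim(\delta_j/\delta_j(x_0))^3$ exists and is smooth and positive. By \eqref{ratio} again, $\chi\mu$ is constant along gliding trajectories in $\Sigma_+$ over $O$. So $\dot\mu=-d\log\chi(v)\,\mu$ there. Being polynomial in $v$, this identity holds on the whole fibres over $O$. Thus \eqref{J} holds on a dense subset of $S$, hence on $S$.
\end{pf}

\section{Polynomial and analytic first integrals}

Let $F_1,\dots,F_m$ be commuting first integrals defined near an open subset of $\Sigma$, and let $f$ be the restriction of $(F_1,\dots,F_m)$ to this subset.

\begin{lem}\label{rank}
On an open dense set, the rank of $f$ is locally constant and equals the rank of its restriction to the fibre $\Sigma_x$. In particular, it is at most $m-1$.
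\end{lem}

\begin{pf}
The submanifold $TS=\{r=u=0\}$ is symplectic, and $X$ is the Hamiltonian vector field of $H|_{TS}$. The functions $H,F_i$ are even in $u$ for $r=0$, so their brackets with $r$ vanish on $TS$. By Dirac's formula for the bracket on $TS$, their restrictions commute along $\Sigma$. Their Hamiltonian vector fields on $TS$ therefore span isotropic subspaces $E\subset T\Sigma$, invariant under $\Phi^t$.

Restrict to an open set where both ranks are constant. Their difference is the dimension of the intersection of $E$ with the vertical subspace of $TS\to S$, because the latter is Lagrangian. Let $Z$ be a local section of this intersection. Then $[X,Z]$ is a section of $E$, and it projects to $-Z$, regarded as a tangent vector of $S$. The symplectic product of $Z$ and $[X,Z]$ is thus $\pm|Z|^2$, and so $Z=0$.
\end{pf}

\subsection{Polynomial first integrals}

The identity \eqref{darboux} below is a multidimensional counterpart of the one used by Bialy and Mironov \cite{BM}.

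\begin{prop}\label{ppoly}
If the billiard is polynomially integrable, then \eqref{J} holds on $S$.
\end{prop}

\begin{pf}
Take $(x_0,v_0)$ in the dense set of Lemma \ref{rank}. The $m$ polynomials $f_i(x_0,\cdot)$ on the sphere of dimension $m-1$ satisfy a nontrivial polynomial relation $\mathcal P=0$. By Lemma \ref{rank} and the constant rank theorem, $\mathcal P(f)=0$ near $(x_0,v_0)$, and hence on all fibres over a neighborhood $O$ of $x_0$.

The first integral $G=\mathcal P(F_1,\dots,F_m)$ is even in $u$ for $r=0$. As $u^2=1-|w|^2$, it is a polynomial in $w$ there, divisible by $1-|w|^2$ over $O$. It is not identically zero over $O$: otherwise it would vanish on an open subset of the phase space, contrary to the independence of the $F_i$. Thus
\[
G=(1-|w|^2)^kg(x,w)=\theta^{2k}g\big(x,\sqrt{1-\theta^2}\,v\big),\qquad k\ge1,
\]
where $g$ is a polynomial with smooth coefficients, and $g|_{\Sigma_x}\ne0$ for $x$ in a nonempty open set $O'\subset O$. By \eqref{T}, the coefficient of $\theta^{2k+1}$ in $G\circ T=G$ gives
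\begin{equation}\label{darboux}
3\mu\dot g+2k\dot\mu g=0
\end{equation}
on $\Sigma_+$, and hence on the whole fibres over $O$.

Replace all coefficients by their Taylor series at a point of $O'$, and let $\mathbb K$ be the field of fractions of the real formal power series. Then $X$ is a derivation of the normal domain $\mathcal R=\mathbb K[v]/(|v|^2-1)$, and $g,\mu$ are nonzero elements of $\mathcal R$. Let $\pi$ be a uniformizer at a prime of height one containing $\mu$. By \eqref{darboux}, $(3\,\mathrm{ord}\,g+2k\,\mathrm{ord}\,\mu)\dot\pi/\pi$ is regular at this prime, and hence so is $\dot\mu/\mu$. By normality, $\dot\mu/\mu\in\mathcal R$.

The degree in $v$ is additive on $\mathcal R$, because $|v|^2$ is irreducible over $\mathbb K$, and $X$ raises it by at most one. So $\dot\mu/\mu$ has degree at most one. The minors expressing \eqref{J} therefore have zero Taylor series at the chosen point, and in particular vanish there. Since $O$ can be taken arbitrarily small, \eqref{J} holds on a dense subset of $S$, hence on $S$.
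\end{pf}

\subsection{Analytic first integrals}

By \eqref{T}, the operator $T^*-1$ raises the order in $\theta$. Thus
\[
\mathcal L=\log T^*=\sum_{i\ge1}\frac{(-1)^{i+1}}{i}(T^*-1)^i
\]
is a vector field whose components are formal power series in $\theta$. It is the formal interpolating flow of Melrose \cite{Me}. We will show that analytic integrability makes $\mathcal L$ convergent, and that convergence implies \eqref{J}.

\begin{lem}\label{converges}
If the billiard is analytically integrable near a point of $\Sigma_+$, then $\mathcal L$ converges near some point of $\Sigma_+\times\{0\}$.
\end{lem}

\begin{pf}
We first improve the integrals, in the manner of Ziglin's lemma \cite{Zi}. Regard the $F_i$ as functions of $(z,\theta)$. They are independent and $T$-invariant, and $\Omega$ vanishes on their regular level sets. Call an analytic germ at a point of $\Gamma=\{\theta=0\}$ \emph{admissible} if it is $T$-invariant and functionally dependent on the $F_i$.

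By Lemma \ref{rank}, near a generic point of $\Gamma$, one of the $F_i$ minus a function of the others vanishes on $\Gamma$. At a generic point this difference is a power of $\theta$ times a unit. Extracting a root, we get an admissible germ $g_0$ equal to $\theta$ times a unit. In the domain of $g_0$, choose a point of $\Gamma$ and admissible germs $g_1,\dots,g_k$ whose restrictions to $\Gamma$ have independent differentials, with $k$ maximal.

For an admissible $F$, maximality gives $F=\Psi(g_1,\dots,g_k)$ on $\Gamma$ for some analytic $\Psi$, and $(F-\Psi(g_1,\dots,g_k))/g_0$ is again admissible. Repeating this, we see from the Taylor series that $F$ is a function of $g_0,\dots,g_k$. Hence $k=m-1$. The level sets of $g=(g_0,\dots,g_{m-1})$ form a regular foliation, and $\Omega$ vanishes on its leaves.

Write $\Omega=\sum dg_i\wedge\eta_i$ with analytic one-forms $\eta_i$. Their restrictions to the leaves are closed and $T$-invariant, since $\Omega$ is. Let $\varphi_i$ be analytic primitives of the $\eta_i$ along the leaves. Then $T^*\varphi_i-\varphi_i$ is a function of $g$, so
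\[
\mathcal Lg_i=0,\qquad \mathcal L\varphi_i=T^*\varphi_i-\varphi_i
\]
are convergent. The Jacobian of $(g,\varphi)$ is not identically zero because $\Omega^m\ne0$. At a generic point of $\Gamma$ it is a power of $\theta$ times a unit, and there $\mathcal L$ converges by Cramer's rule.
\end{pf}

Let $\Sigma^\C$ be the product of a small complex polydisc of values of $x$ and the quadric $v_1^2+\dots+v_m^2=1$ in $\C^m$. The use of Bernstein's inequality in the next lemma follows an idea of P\'erez-Marco \cite{PM}.

\begin{lem}\label{bernstein}
Suppose that $S$ is analytic and $\mathcal L$ converges near a point of $\Sigma_+\times\{0\}$ over $x_0$. Take a sufficiently small polydisc centered at $x_0$. Then the coefficients of $\theta^j$, $j\ge1$, in the components of $\mathcal L$ are holomorphic on $\Sigma^\C\cap\{\mu\ne0\}$, and on each compact subset they are bounded by $C^j$ for some $C$.
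\end{lem}

\begin{pf}
Let $\mathcal B_d$ be the ring of series $\sum g_j\theta^j$, where $g_j$ is a polynomial of degree at most $dj$ in $v$ and $\mu^{-1}$, with coefficients holomorphic in $x$. The coefficient of $t^i$ in a solution of \eqref{fermi} is a polynomial of degree at most $i+1$ in the initial velocity. So the equation $r(t)/t=0$ has the form
\[
t=\mu^{-1}\Big(2\theta+\sum_{a+i\ge2}c_{ai}(x,v)\theta^at^i\Big),\qquad \deg_vc_{ai}\le i+2 .
\]
By induction, the coefficient of $\theta^j$ in its solution has degree at most $d_0(2j-1)$, for some $d_0$. Hence $z_1-z$ and $\theta_1/\theta-1$ belong to $\mathcal B_{d-3}$ for large $d$, and they have no constant terms. A derivative in $x$ or $v$ raises the degree by at most three. By Taylor's formula $T^*$ preserves $\mathcal B_d$, and so the components of $\mathcal L$ belong to $\mathcal B_d$.

If $\sum g_j\theta^j$ is one of them, then $\mu^{dj}g_j$ is a polynomial in $v$ of degree $O(j)$. By the convergence, it is bounded by $C_0^j$ for $x$ in the polydisc and $v$ in an open subset of the real sphere. Bernstein's inequality says that a polynomial of degree $N$ bounded by $1$ on a fixed real interval is bounded by $C_1^N$ on a fixed compact subset of $\C$. Real stereographic charts cover the complex quadric. We clear the denominators in such a chart and apply the inequality in each variable, which gives the required bound.
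\end{pf}

The following germs describe $T$ at the complex zeros of $\mu$. For $N\ge3$ let $\Pi(\rho)=1+\rho+\dots+\rho^{N-1}$, and define $\phi_N(s)=s+O(s^2)$ by
\begin{equation}\label{model}
s=\Pi(\rho)-N,\qquad \phi_N(s)=N-\Pi(1/\rho),\qquad \rho\text{ near }1 .
\end{equation}
Note that $\phi_N^{-1}(s)=-\phi_N(-s)$. The continuation argument below is of a kind familiar from the theory of fractional iteration \cite{Ba}.

\begin{lem}\label{diverges}
The formal vector field $\log\phi_N^*$ diverges.
\end{lem}

\begin{pf}
If $|\rho|\le1$ and $\rho\ne1$, then $\re\Pi(\rho)<N$. The critical points of $\Pi$ lie in the closed unit disc by the Gauss--Lucas theorem, and $\Pi'(1)\ne0$. Hence $\rho(s)$ continues holomorphically to a neighborhood of $\mathbb H=\{\re s\ge0\}$, with $|\rho|>1$ on $\mathbb H\setminus\{0\}$. So $\phi_N$ maps $\mathbb H\setminus\{0\}$ into a bounded part of the interior of $\mathbb H$. For $s>0$ we have $\phi_N'(s)>0$ and $0<\phi_N(s)<s$, since $\Pi(\rho)+\Pi(1/\rho)>2N$. The iterates of $\phi_N$ thus tend to $0$ on the positive axis and, by Vitali's theorem, on $\mathbb H$.

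Suppose that $\log\phi_N^*$ converges. It is a nonzero invariant vector field, so the dual one-form $\eta$ is an invariant meromorphic germ at $0$. Pulling it back by the iterates of $\phi_N$, we extend $\eta$ along $\mathbb H$. Using $-\phi_N(-s)$, we extend it along $-\mathbb H$. The extensions agree near $0$, hence along the imaginary axis. So $\eta$ is meromorphic on $\C$. It has no zeros or poles on the positive axis, since it has none in a punctured neighborhood of $0$.

The pull-backs of $\eta$ by $\Pi(\rho)-N$ and by $N-\Pi(1/\rho)$ agree near $\rho=1$, and so on $\C\setminus\{0\}$. The second one is holomorphic and nonzero at $\rho=\infty$, because $N-\Pi(0)>0$ and $\Pi'(0)=1$. The first one is invariant under the local deck group of $\Pi$ at $\infty$, a rotation group of order $N-1\ge2$. A holomorphic one-form with such an invariance vanishes at the center, a contradiction.
\end{pf}

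\begin{prop}\label{panal}
If the billiard is analytically integrable near a point of $\Sigma_+$, then \eqref{J} holds on $S$.
\end{prop}

\begin{pf}
Choose $\Sigma^\C$ according to Lemmas \ref{converges} and \ref{bernstein}. Suppose that $X$ is not tangent to some irreducible component of $\{\mu=0\}$. Near a generic point $z_*$ of this component we have $\mu=\zeta^{N-2}$, where $N\ge3$, $\zeta$ is holomorphic, and $\dot\zeta(z_*)\ne0$. In \eqref{fermi} put
\[
\theta=\zeta^{N-1}\sigma,\qquad t=\zeta\tau,\qquad r=\zeta^Ny,
\]
where $\zeta=\zeta(z)$ is evaluated at the initial point. For bounded $\sigma$ and $\tau$, these equations give
\[
(x(t),w(t))=\Phi^t(z)+O(\zeta^N),\qquad \frac{d^2y}{d\tau^2}=-(1+\dot\zeta\tau)^{N-2}+O(\zeta),
\]
with $y=0$, $dy/d\tau=\sigma$ at $\tau=0$. In particular, $y$ is holomorphic in $(z,\sigma,\tau)$ also at $\zeta=0$. By the implicit function theorem for $y/\tau$, the map $T$ is holomorphic in the variables $(z,\sigma)$ near $(z_*,0)$.

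On $\{\zeta=0\}$ it fixes $z$. With $\rho=1+\dot\zeta\tau$, the equation $y/\tau=0$ and the formula $\sigma_1=-\rho^{1-N}dy/d\tau$ become
\[
N(N-1)\dot\zeta\sigma=\Pi(\rho)-N,\qquad N(N-1)\dot\zeta\sigma_1=N-\Pi(1/\rho).
\]
Thus $T$ acts on the line $z=z_*$ as the germ \eqref{model}, up to a linear change of the variable.

Write $\mathcal L\sigma=\sum c_j(z)\sigma^j$. The coefficients are holomorphic in a fixed neighborhood of $z_*$. Take a small disc centered at $z_*$ and transversal to $\{\zeta=0\}$. By Lemma \ref{bernstein} and the chain rule, $|c_j|\le C^j$ on its boundary, and hence at $z_*$ by the maximum principle. This contradicts Lemma \ref{diverges}.

So $X$ is tangent to all components of $\{\mu=0\}$, and $\dot\mu/\mu$ is holomorphic on $\Sigma^\C$. For real $x$ it is a real rational function without poles on a smooth affine quadric, that is, a polynomial in $v$. On an open set where the degree of $\mu|_{\Sigma_x}$ is constant, the degree of $\dot\mu/\mu$ is at most one, as in the proof of Proposition \ref{ppoly}. Thus \eqref{J} holds on an open subset of $S$ and, by analyticity, on $S$.
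\end{pf}

\section{Classification of integrable magnetic billiards}

We have now collected everything needed for the main theorem.

\begin{thm}\label{main}
Let $n\ge3$, let $\kappa\in\mathrm{so}(n)$ be nonzero, and let $D\subset\R^n$ be a bounded convex domain whose boundary $S$ is smooth and has positive definite second fundamental form. The following properties of the magnetic billiard \eqref{motion} are equivalent.

{\rm(i)} It has convex caustics accumulating on $S$.

{\rm(ii)} It is polynomially integrable.

{\rm(iii)} It is analytically integrable near some point of $\Sigma_+$.

{\rm(iv)} The dimension $n$ is even, $\kappa^2$ is a scalar matrix, and
\[
D=\{\gamma\in\R^n\,\vert\,\langle M(\gamma-\gamma_0),\gamma-\gamma_0\rangle<1\},
\]
where $\gamma_0\in\R^n$ and $M$ is a positive definite symmetric matrix commuting with $\kappa$.
\end{thm}

\begin{pf}
By Propositions \ref{pcaustic}, \ref{ppoly} and \ref{panal}, each of (i), (ii), (iii) implies the Joachimsthal condition on $S$, and hence (iv), by Theorem \ref{rigid}. Conversely, the equations \eqref{motion} are invariant under translations, so (iv) implies the other three properties by Theorem \ref{examples}.
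\end{pf}

\begin{rem}
A change of the speed amounts to a rescaling of $\kappa$, which does not affect {\rm(iv)}. Thus integrability on one energy level implies integrability on all of them, by means of first integrals of degree at most two in momenta.
\end{rem}

\begin{rem}
For a ball, the gliding flow is Liouville integrable for every $\kappa$ \cite{BKM,DGJ}. By Theorem \ref{main}, the billiard within the ball is nevertheless integrable only when $\kappa^2$ is scalar.
\end{rem}

\begin{rem}
For $n=2$, condition {\rm(iv)} describes the discs, in agreement with the planar conjecture. Our proofs do not cover that case, since they use that the fibres $\Sigma_x$ have positive dimension.
\end{rem}

Theorem \ref{main} does not treat first integrals which are merely smooth, because their level sets need not define caustics. We expect that they give no new examples.

\begin{con}
Under the assumptions of Theorem \ref{main}, if the billiard has $n-1$ commuting smooth first integrals on $\overline D\times S^{n-1}$, independent on a dense set, then {\rm(iv)} holds.
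\end{con}

\end{document}
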